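\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbf{R}}
\newcommand{\Dir}{\mathcal{D}}
\newcommand{\Res}{\mathcal{R}}
\newcommand{\Q}{\mathcal{Q}}
\newcommand{\V}{\mathcal{V}}
\newcommand{\eps}{\epsilon}
\newcommand{\dist}{\operatorname{dist}}

\begin{document}

\title[Schr\"odinger maps to manifolds of bounded curvature]{Global regularity of Schr\"odinger maps from $\R^{2+1}$ to K\"ahler manifolds of bounded curvature}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that a smooth Schr\"odinger map from the plane to a complete K\"ahler manifold exists for all time if the product of its energy and the supremum of the curvature of the target is below an absolute constant. The target need not be compact, and nothing is assumed about its dimension, its injectivity radius or the derivatives of its curvature. The proof combines a pointwise null structure of the pulled-back curvature with the bilinear virial identity of Planchon and Vega.
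\end{abstract}

\maketitle

\section{Introduction}

Let $N$ be a K\"ahler manifold with complex structure $J$ and curvature tensor $R$. A Schr\"odinger map $u:\R\times\R^2\to N$ is a solution of
\begin{equation}\label{SM}
\partial_tu=J(D_1\partial_1u+D_2\partial_2u),\qquad u(0)=u_0,
\end{equation}
where $D$ is the induced connection on $u^*TN$. This is the Hamiltonian flow of the Dirichlet energy, and for $N=S^2$ it is the Landau--Lifshitz model of a ferromagnet. The energy is conserved, and in two space dimensions it is invariant under the scaling $u\mapsto u(\lambda^2t,\lambda x)$.

Smooth data give smooth solutions for a short time, by work of Sulem, Sulem and Bardos \cite{SSB}, Ding and Wang \cite{DW} and McGahagan \cite{Mc}. Large solutions into $S^2$ can become singular, as shown by Merle, Rapha\"el and Rodnianski \cite{MRR} and Perelman \cite{Pe}. We ask whether small energy prevents this for a general target, and on what the required smallness depends.

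Chang, Shatah and Uhlenbeck \cite{CSU} expressed $du$ in a moving frame and obtained global results for surface targets in one dimension, and for small symmetric data in two. Rodnianski, Rubinstein and Staffilani \cite{RRS} treated maps from the line to complete K\"ahler manifolds. In the plane and without symmetry, global regularity at small energy was proved for $S^2$ by Bejenaru, Ionescu, Kenig and Tataru \cite{BIKT}, using the caloric gauge and spaces built on local smoothing and maximal function estimates. Tataru \cite{KTV} then posed the problem for general compact K\"ahler targets, and it was solved by Li \cite{Li}.

A second line of work rests on the bilinear virial identities of Planchon and Vega \cite{PV} and Colliander, Grillakis and Tzirakis \cite{CGT}. They were brought to Schr\"odinger maps by Smith \cite{Sm} and Dodson and Smith \cite{DS}. Dodson \cite{Do} used them for data of small Besov norm, and Dodson and Marzuola \cite{DM} carried that approach over to K\"ahler targets. In these papers the identity is applied to Littlewood--Paley pieces of gauged fields, together with Strichartz estimates. Wang and Zhou \cite{WZ} used a related div-curl lemma for closed curves in K\"ahler manifolds.

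The target enters the equation satisfied by $du$ only through the coefficient $R(u)$. Put
\[
\Lambda=\sup\{|R(X,Y)Z|:\ |X|=|Y|=|Z|=1\},
\]
which is comparable, with absolute constants, to the supremum of the modulus of the sectional curvature. The number $\Lambda\|du_0\|_{L^2}^2$ is unchanged by dilations of the domain and of the target, so one may hope that its smallness alone implies regularity. This does not follow from the results above. Frequency localized estimates for the nonlinearity require regularity of $R(u)$, and in \cite{Li} this is obtained from an isometric embedding of $N$ and from bounds on the covariant derivatives of $R$. The resulting threshold depends on all of these.

In this paper $R(u)$ is never differentiated in the main estimate, and no frame is chosen. The virial identity is applied covariantly. Its main error is the force exerted by the pulled-back curvature, and a null structure bounds the \emph{absolute value} of this force by the positive term of the identity. For wave maps, the curl equation for $du$ is known to turn the curvature into a null form after a Hodge decomposition in the Coulomb gauge; see Krieger \cite{Kr}. We use a pointwise, Galilean invariant form of this cancellation. Regularity is then measured with the resolvent of a Dirac operator, in the spirit of the geometric Littlewood--Paley theory of \cite{KR}.

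For $o\in N$ let $\mathcal H_o$ be the set of smooth maps $u:\R^2\to N$ such that $\dist(u,o)$ and all $D^kdu$, $k\ge0$, lie in $L^2$. By a \emph{smooth solution} we mean a smooth map solving \eqref{SM} for which these norms are bounded on compact time intervals.

\begin{theorem}\label{main}
There are absolute constants $\eps_0,C>0$ with the following property. Let $N$ be a complete K\"ahler manifold with $\Lambda<\infty$, and let $u_0\in\mathcal H_o$ satisfy
\[
\Lambda\,\|du_0\|_{L^2}^2\le\eps_0^2 .
\]
Then \eqref{SM} has a unique smooth solution on $\R\times\R^2$, and
\begin{equation}\label{bounds}
\|du\|_{L^\infty_tL^4_x}^2+\|du\|_{L^4_tL^\infty_x}^2\le C\,\|du_0\|_{L^2}\|Ddu_0\|_{L^2}.
\end{equation}
\end{theorem}

The theorem covers, for instance, asymptotically locally Euclidean K\"ahler manifolds, the complete K\"ahler--Einstein metrics of smooth strictly pseudoconvex domains, and targets on which $\nabla R$ is unbounded. To our knowledge the uniformity of the threshold is new for compact targets as well. For a fixed compact target, \cite{Li} also gives scattering and time-independent bounds on higher Sobolev norms. We make no such claims here.

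\section{Outline of the argument}

\subsection{Basic formulation of the problem}
We may assume that $u_0$ is not constant. Write $\eps=\eps_0$. After multiplying the metric of $N$ by a constant and rescaling the domain, we have
\begin{equation}\label{norm}
\Lambda\le1,\qquad\|du_0\|_2=\eps,\qquad\|Ddu_0\|_2=\eps/2.
\end{equation}
Replacing $J$ by $-J$ reverses time, so we consider only $t\ge0$. The notation $A\lesssim B$ means $A\le CB$ with an absolute constant.

We write $i$ for $J$ and $\langle\cdot,\cdot\rangle$ for the real fibre metric. Latin indices take the values $1,2$, the index $0$ refers to time, and repeated indices $k$ are summed. The fields $\psi_\alpha=\partial_\alpha u$ satisfy
\begin{equation}\label{divcurl}
D_\alpha\psi_\beta=D_\beta\psi_\alpha,\qquad\psi_0=iD_k\psi_k,\qquad
F_{\alpha\beta}:=[D_\alpha,D_\beta]=R(\psi_\alpha,\psi_\beta).
\end{equation}
Since $N$ is K\"ahler, $i$ commutes with $D_\alpha$ and with the skew operators $F_{\alpha\beta}$. We put $|F_0|=|F_{01}|+|F_{02}|$, using operator norms.

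Let $\V$ be the bundle of forms of all degrees on $\R^2$ with values in $u^*TN$, and let $\psi=du=\psi_kdx^k$. The operators $\gamma_j=dx^j\wedge{}-\iota_{\partial_j}$ are skew, anticommute and square to $-1$. The Dirac operator $\Dir=\gamma_kD_k$ satisfies
\begin{equation}\label{weitz}
\Dir^2=-D_kD_k+W,\qquad W=\gamma_1\gamma_2F_{12},\qquad E:=[D_0,\Dir]=\gamma_kF_{0k}.
\end{equation}
Here $W$ is symmetric and commutes with $i$, and we have $|W|\le|F_{12}|\le|\psi|^2$ and $|E|\le|F_0|$. By \eqref{divcurl}, $\psi_0=-i\Dir\psi$ and $D_0\psi=\Dir\psi_0$. Hence
\begin{equation}\label{psi}
D_0\psi=-i\Dir^2\psi ,
\end{equation}
and in particular $\|\psi(t)\|_2=\eps$.

\subsection{The null structure}
The curvature is small wherever $\psi$ is close to a plane wave, whatever its frequency $V$.

\begin{lemma}\label{null}
At every point, and for every $V\in\R^2$,
\[
|F_0|+|V|\,|F_{12}|\lesssim|\psi|\sum_j|(D_j-iV_j)\psi| .
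\]
\end{lemma}

\begin{proof}
Put $\eta_{jk}=(D_j-iV_j)\psi_k$ and $\zeta=V_1\psi_2-V_2\psi_1$. The equation $D_1\psi_2=D_2\psi_1$ reads $i\zeta=\eta_{21}-\eta_{12}$. The antisymmetry of $R$ gives $V_jF_{12}=R(\psi_j,\zeta)$, which bounds the second term. Since $\psi_0=i\eta_{kk}-V_k\psi_k$, we have $F_{0j}=R(i\eta_{kk},\psi_j)-V_kF_{kj}$, which bounds the first.
\end{proof}

We shall take for $V_j$ the mean frequency of the solution on the line $x_j=\text{const}$. The deviation from this mean is exactly what the virial identity controls.

\subsection{Localizing in frequency}
Let $u$ be a smooth solution on $[0,T]$. Its range is relatively compact, so $F$ and its covariant derivatives are bounded. At each time $\Dir$ is therefore self-adjoint on $L^2$, with domain $\{w:\ w,Dw\in L^2\}$. For $0<h\le1$ set
\[
\Res_\pm=(1\pm ih\Dir)^{-1},\qquad m(\lambda)=\frac{\lambda}{1+\lambda^2},\qquad
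\phi_h=m(h\Dir)\psi=\frac1{2i}(\Res_--\Res_+)\psi .
\]
Thus $\phi_h$ is the part of $\psi$ at frequency about $1/h$.

If the bundles at different times are identified by parallel transport, then $\Dir(t)-\Dir(0)$ is a smooth family of bounded operators. Consequently $[D_0,\Res_\pm]=\mp ih\Res_\pm E\Res_\pm$, and
\begin{equation}\label{phi}
D_0\phi_h=-i\Dir^2\phi_h+G_h,\qquad G_h=\frac h2\sum_\pm\Res_\pm E\Res_\pm\psi .
\end{equation}
The potential $W$ does not appear in $G_h$. This is the reason for using $\Dir$ rather than $D_kD_k$, whose commutator with $W$ would involve $\nabla R$.

Call a section \emph{regular} if it is smooth and all its covariant derivatives are bounded in $L^2_x$ on $[0,T]$. By elliptic regularity, $\phi_h$ and $G_h$ are regular. The bounds implicit in this statement depend on the solution, and we use them only to justify computations.

\subsection{The bootstrapping argument}
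Fix $\sigma=3/5$. We shall improve the hypothesis
\begin{equation}\label{B}
\|\phi_h(t)\|_2\le2\eps h^\sigma\qquad(0\le t\le T,\ \ 0<h\le1).
\end{equation}
Since $\sigma>1/2$, it controls the boundary terms in the virial identity. We apply that identity first to the pair $(\psi,\phi_h)$, where the errors are absorbed because the energy is small. We then apply it to $\phi_h$ alone, and gain a factor $h^{2\sigma}$. Together the two estimates show that $\|\phi_h\|_2^2$ changes by at most $C\eps^4h^{1+\sigma/3}$, and $1+\sigma/3=2\sigma$. The second estimate also bounds $\psi$ in $L^4_tL^\infty_x$, which allows the solution to be continued.

\section{Technical preparations}

Let $\ell^j_a$ be the line $\{x_j=a\}$. For a regular section $w$ of $\V$ or $\V\oplus\V$ define the following functions of $(t,a)$:
\[
n_j=\int_{\ell^j_a}|w|^2,\qquad p_j=\int_{\ell^j_a}\langle D_jw,iw\rangle,\qquad e_j=\int_{\ell^j_a}|D_jw|^2,
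\]
\[
v_j=\frac{p_j}{n_j},\qquad d_j=\|(D_j-iv_j)w\|_{L^2(\ell^j_a)},\qquad s_j=\frac1{n_j}\int_{\ell^j_a}|w|^6 .
\]
We set $v_j=s_j=0$ where $n_j=0$. A superscript, as in $n_j^w$, indicates the section when necessary. Note that $p_j=n_jv_j$ and $e_j=d_j^2+n_jv_j^2$. Put
\[
q(w)=\sum_j\int n_jd_j^2\,da,\qquad
\Q(w)=\sup_{z\in\R}\sum_j\int_0^T\!\!\int n_j(t,a+z)\,d_j(t,a)^2\,da\,dt .
\]
Then $\int_0^Tq(w)\,dt\le\Q(w)<\infty$. We also need
\[
M(w)=\sup_t\|w(t)\|_2^2,\qquad
P(w)=\sup\Big(n_j(t,a)+\Big|\int_Ip_j(t,b)\,db\Big|\Big),
\]
where the last supremum is over $j,t,a$ and all half-lines $I$. Finally, local averages at scale $h$ are denoted by
\[
[w]_h=(k_h*|w|^2)^{1/2},\qquad k_h(x)=(2\pi h^2)^{-1}e^{-|x|/h}.
\]

The results below are proved in Section~\ref{tech}. The first is a covariant version, with sources, of the estimate in \cite{PV}.

\begin{lemma}\label{virial}
Let $w,G$ be regular and $D_0w=-i\Dir^2w+G$ on $[0,T]$. Put
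\[
S_0=\sup_c\Big|\iint\langle G,cw\rangle\,dx\,dt\Big|,\qquad
S_1=\sup_{c,j}\Big|\iint\langle G,cD_jw\rangle\,dx\,dt\Big|,
\]
where $c(t,x)$ ranges over measurable complex functions with $|c|\le1$. Put also
\begin{align*}
\mathcal F&=\iint\big(|F_0||w|^2+|F_{12}||w||Dw|\big)\,dx\,dt,\\
\Pi&=\sup_{j,z}\iint n_j(t,a+z)\Big(\int_{\ell^j_a}|\psi|^2|w|^2\Big)da\,dt .
\end{align*}
Then
\[
\Q(w)\lesssim M(w)\big(P(w)+\mathcal F+S_1\big)+P(w)S_0+\Pi .
\]
\end{lemma}

The next lemma converts $q$ into bounds on $|w|$.

\begin{lemma}\label{interp}
At each time, for $j=1,2$ and $h>0$,
\[
\int s_j\,da\lesssim q(w),\qquad\int n_j^4\,da\lesssim\|w\|_2^4\,q(w),\qquad
\|[w]_h\|_\infty^4\lesssim h^{-1}q(w).
\]
\end{lemma}

In the following two lemmas we assume \eqref{norm} and \eqref{B}, with $\eps$ small and $0<h\le1$.

\begin{lemma}\label{spectral}
At each time $\|\psi\|_4\lesssim\eps$, and $\|Dw\|_2\lesssim\|\Dir w\|_2+\|w\|_2$ for all $w$ in the domain of $\Dir$. Moreover
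\[
P(\psi)\lesssim\eps^2,\qquad P(\phi_h)\lesssim\eps^2h^{2\sigma-1}.
\]
\end{lemma}

\begin{lemma}\label{resolvent}
Let $\xi$ be an $L^2$ section of $\V$ at a fixed time.
\begin{enumerate}
\item[(a)] Pointwise, $[\Res_\pm\xi]_h+h[D\Res_\pm\xi]_h\lesssim[\xi]_h$.
\item[(b)] If $[\xi]_h\le[w]_h$ everywhere, then
\[
\|\Res_\pm\xi\|_{L^6(\ell^j_a)}^3\lesssim\int k_h(y)\,\|w\|_{L^6(\ell^j_{a+y_j})}^3\,dy .
\]
\item[(c)] If $\xi$ is regular, then $\|(1+h^2\Dir^2)^{-1}\xi\|_\infty\lesssim\|[\xi]_h\|_\infty$.
\end{enumerate}
\end{lemma}

Lastly we need the local theory in a form that allows a noncompact target.

\begin{proposition}\label{local}
Let $N$ be a complete K\"ahler manifold with $\Lambda\le1$, and let $u_0\in\mathcal H_o$. Then \eqref{SM} has a unique smooth solution on a maximal interval $[0,T_*)$. If $T_*<\infty$, then
\[
\sup_{t<T_*}\|\psi(t)\|_4+\int_0^{T_*}\|\psi(t)\|_\infty^2\,dt=\infty .
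\]
\end{proposition}

\section{Proof of Theorem~\ref{main}}

The theorem will follow from the next statement.

\begin{proposition}\label{boot}
Let $u$ be a smooth solution on $[0,T]$ satisfying \eqref{norm} and \eqref{B}. If $\eps$ is smaller than an absolute constant, then
\[
\|\phi_h(t)\|_2\le\tfrac32\eps h^\sigma\quad(0\le t\le T,\ 0<h\le1),\qquad
\|\psi\|_{L^4([0,T];L^\infty)}\lesssim\eps .
\]
\end{proposition}

To prove it, fix $h$ and write $\phi=\phi_h$. The pair $U=(\psi,\phi)$ solves the equation of Lemma~\ref{virial} with source $(0,G_h)$. Put
\[
X=\Q(U),\qquad Z=\Q(\phi).
\]
By \eqref{B} and Lemma~\ref{spectral},
\begin{equation}\label{MP}
M(U)+P(U)\lesssim\eps^2,\qquad M(\phi)\lesssim\eps^2h^{2\sigma},\qquad P(\phi)\lesssim\eps^2h^{2\sigma-1}.
\end{equation}
In what follows $w$ stands for either $U$ or $\phi$. We estimate in turn the terms in Lemma~\ref{virial}.

\subsection{Treating the force}
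Let $\delta_j(t,x)=|(D_j-iv_j^U(t,x_j))U|$, so that $\|\delta_j\|_{L^2(\ell^j_a)}=d_j^U$. Apply Lemma~\ref{null} at each point with $V=(v_1^U(t,x_1),v_2^U(t,x_2))$. This gives
\begin{equation}\label{Fbound}
|F_0|+|V||F_{12}|\lesssim|U|(\delta_1+\delta_2).
\end{equation}
Define $\Theta(w)$ by
\[
\Theta(w)^3=\sup_z\sum_j\iint d_j^U(t,a)\,\|w\|_{L^6(\ell^j_{a+z})}^3\,da\,dt .
\]
The cube of the $L^6$ norm equals $(n_j^ws_j^w)^{1/2}$, and $n_j^w\le n_j^U$. The Cauchy--Schwarz inequality and Lemma~\ref{interp} therefore give
\begin{equation}\label{Theta}
\Theta(U)^3\lesssim X,\qquad\Theta(\phi)^3\lesssim X^{1/2}Z^{1/2}.
\end{equation}
We have $|Dw|\le\delta_1+\delta_2+|V||U|$ and $|F_{12}|\le|U|^2$. By \eqref{Fbound}, the integrand of $\mathcal F$ is thus $\lesssim|U|^3(\delta_1+\delta_2)$. Apply Cauchy--Schwarz on the lines $\ell^j_a$ to the term containing $\delta_j$. We obtain
\begin{equation}\label{force}
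\mathcal F\lesssim\Theta(U)^3\lesssim X.
\end{equation}

\subsection{Treating the source}
We claim that if $\xi(t)$ is a measurable family of $L^2$ sections with $[\xi]_h\le[w]_h$, then
\begin{equation}\label{source}
\int_0^T\Big|\int\langle G_h,\xi\rangle\,dx\Big|\,dt\lesssim h\,\Theta(U)^2\Theta(w).
\end{equation}
Indeed, the adjoint of $\Res_\pm$ is $\Res_\mp$. By \eqref{phi} and \eqref{Fbound}, the left side is at most a constant times
\begin{multline*}
h\sum_{\pm,j}\iint\delta_j\,|U|\,|\Res_\pm\psi|\,|\Res_\mp\xi|\,dx\,dt\\
\le h\sum_{\pm,j}\iint d_j^U\,\|U\|_{L^6(\ell^j_a)}\|\Res_\pm\psi\|_{L^6(\ell^j_a)}\|\Res_\mp\xi\|_{L^6(\ell^j_a)}\,da\,dt .
\end{multline*}
Use H\"older's inequality with exponents $3,3,3$ for the measure $d_j^U\,da\,dt$. Since $\int k_h=1$, Lemma~\ref{resolvent}(b) bounds the three factors by constant multiples of $\Theta(U)$, $\Theta(U)$ and $\Theta(w)$. This proves \eqref{source}.

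If $|c|\le1$, then $[c\phi]_h\le[U]_h$. By Lemma~\ref{resolvent}(a) we also have $h[cD_j\phi]_h\lesssim[\psi]_h\le[U]_h$. Hence, for both choices of $w$,
\begin{equation}\label{S}
S_0\lesssim hX,\qquad S_1\lesssim X.
\end{equation}

\subsection{Treating the term $\Pi$}
H\"older's inequality on a line gives $\|w\|_{L^4(\ell^j_a)}^2\le n_j^{1/2}s_j^{1/4}$. Since $|\psi|\le|U|$, a second application, with norms taken in $(t,a)$, gives
\[
\Pi\le\max_j\|n_j^w\|_4^{3/2}\|s_j^w\|_1^{1/4}\|n_j^U\|_4^{1/2}\|s_j^U\|_1^{1/4}.
\]
By Lemma~\ref{interp}, $\|n_j^w\|_4\lesssim M(w)^{1/2}\Q(w)^{1/4}$ and $\|s_j^w\|_1\lesssim\Q(w)$. Therefore
\begin{equation}\label{Pi}
\Pi\lesssim M(w)^{3/4}\Q(w)^{5/8}M(U)^{1/4}X^{3/8}.
\end{equation}

\subsection{Closing the estimates}
Insert \eqref{MP}, \eqref{force}, \eqref{S} and \eqref{Pi} in Lemma~\ref{virial}. For $w=U$ the result is $X\lesssim\eps^4+\eps^2X$. As $X$ is finite and $\eps$ is small,
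\begin{equation}\label{X}
X\lesssim\eps^4 .
\end{equation}
For $w=\phi$ we then get
\[
Z\lesssim\eps^4h^{2\sigma}+\eps^{7/2}h^{3\sigma/2}Z^{5/8}
\le\eps^4h^{2\sigma}+\eps^2(\eps^4h^{2\sigma})^{3/8}Z^{5/8},
\]
and so
\begin{equation}\label{Z}
Z\lesssim\eps^4h^{2\sigma}.
\end{equation}

By \eqref{norm}, $\|\phi(0)\|_2\le h\|\Dir\psi(0)\|_2\le h\eps$. Equation \eqref{phi} gives $\frac d{dt}\|\phi\|_2^2=2\int\langle G_h,\phi\rangle\,dx$. Using \eqref{source} with $\xi=w=\phi$, and then \eqref{Theta}, \eqref{X} and \eqref{Z}, we find
\[
\|\phi(t)\|_2^2\le\eps^2h^2+Ch\,X^{5/6}Z^{1/6}\le\eps^2h^2+C'\eps^4h^{1+\sigma/3}.
\]
Since $1+\sigma/3=2\sigma$, this proves the first assertion of Proposition~\ref{boot}.

For the second, differentiate $(1+h^2\lambda^2)^{-2}$ in $h$ to obtain
\[
\psi=(1+\Dir^2)^{-2}\psi+4\int_0^1(1+h^2\Dir^2)^{-1}m(h\Dir)\phi_h\,\frac{dh}h .
\]
Both $(1+h^2\Dir^2)^{-1}=\Res_+\Res_-$ and $m(h\Dir)$ are built from $\Res_\pm$. Lemma~\ref{resolvent}(a),(c) and Lemma~\ref{interp} therefore give
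\[
\|\psi\|_\infty\lesssim\|[\psi]_1\|_\infty+\int_0^1\|[\phi_h]_h\|_\infty\frac{dh}h
\lesssim q\big((\psi,\phi_1)\big)^{1/4}+\int_0^1h^{-1/4}q(\phi_h)^{1/4}\frac{dh}h .
\]
Take the $L^4$ norm in time and use \eqref{X} and \eqref{Z}:
\[
\|\psi\|_{L^4_tL^\infty_x}\lesssim\eps+\eps\int_0^1h^{\sigma/2-1/4}\frac{dh}h\lesssim\eps .
\]
This completes the proof of Proposition~\ref{boot}.\qed

\subsection{Conclusion}
Let $u$ be the maximal solution from Proposition~\ref{local}, and put
\[
\beta(t)=\sup_{0<h\le1}h^{-\sigma}\|\phi_h(t)\|_2 .
\]
Then $\beta(0)\le\eps$. By \eqref{phi}, $\|\phi_h\|_2$ is Lipschitz in time with constant $\sup_t\|G_h\|_2\le h\eps\sup|E|$. Hence $\beta$ is continuous on $[0,T_*)$, and Proposition~\ref{boot} shows that it never reaches $2\eps$. By the same proposition and Lemma~\ref{spectral}, the norms of $\psi$ in $L^4_tL^\infty_x$ and $L^\infty_tL^4_x$ on $[0,T_*)$ are $\lesssim\eps$. Proposition~\ref{local} now forces $T_*=\infty$. The two sides of \eqref{bounds} behave in the same way under both rescalings leading to \eqref{norm}, so \eqref{bounds} follows.\qed

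\section{Proof of the technical estimates}\label{tech}

We repeatedly use Kato's inequality in the form
\begin{equation}\label{kato}
\big|\partial_j|w|\big|\le|(D_j-iv)w|\qquad(v\in\R),
\end{equation}
which holds because $\langle iw,w\rangle=0$. It transfers the scalar Sobolev and trace inequalities to sections, with constants independent of the bundle.

\subsection{The virial estimate}

\begin{proof}[Proof of Lemma~\ref{virial}]
Write the equation as $D_0w=iD_kD_kw+Y$ with $Y=G-iWw$. Since $\langle iWw,w\rangle=0$,
\[
\partial_t|w|^2+2\partial_k\langle D_kw,iw\rangle=2\langle G,w\rangle .
\]
For the momentum we start from
\[
\partial_t\langle D_jw,iw\rangle=\langle F_{0j}w,iw\rangle+\partial_j\langle D_0w,iw\rangle-2\langle D_0w,iD_jw\rangle
\]
and substitute the identities
\begin{align*}
\langle D_kD_kw,w\rangle&=\tfrac12\Delta|w|^2-|Dw|^2,\\
2\langle D_kD_kw,D_jw\rangle&=2\partial_k\langle D_kw,D_jw\rangle-\partial_j|Dw|^2-2\langle D_kw,F_{kj}w\rangle .
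\end{align*}
Now fix $j$, integrate over $\ell^j_a$, drop the subscript $j$, and denote $\partial_a$ by a prime. We get
\begin{equation}\label{balance}
\partial_tn+2p'=g_0,\qquad\partial_tp+\big(2e-\tfrac12n''-r\big)'=g_1,
\end{equation}
where
\[
g_0=2\int_{\ell^j_a}\langle G,w\rangle,\qquad r=\int_{\ell^j_a}\big(\langle G,iw\rangle-\langle Ww,w\rangle\big),
\]
\[
g_1=\int_{\ell^j_a}\big(\langle F_{0j}w,iw\rangle+2\langle D_kw,F_{kj}w\rangle-2\langle Y,iD_jw\rangle\big).
\]

For $z\in\R$ write $\tilde f(a)=f(a-z)$, and consider
\[
I(t)=\iint_{a>b+z}\big(p(a)n(b)-n(a)p(b)\big)\,da\,db .
\]
Then $|I|\le2MP$, where $M=M(w)$ and $P=P(w)$. By \eqref{balance},
\begin{equation}\label{dI}
\frac{dI}{dt}=\int\Big(2(e\tilde n+n\tilde e-2p\tilde p)+n'\tilde n'\Big)da
-\int(r\tilde n+n\tilde r)\,da+\int(c_1g_1+c_0g_0)\,da,
\end{equation}
with
\[
c_1(a)=\int_{-\infty}^{a-z}n-\int_{a+z}^\infty n,\qquad c_0(a)=\int_{a+z}^\infty p-\int_{-\infty}^{a-z}p .
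\]
We have $|c_1|\le M$, $|c_0|\le2P$ and $n\le P$. After integration in time, the $r$ terms are therefore $O(PS_0+\Pi)$, the $g_1$ term is $O(M\mathcal F+MS_1)$, and the $g_0$ term is $O(PS_0)$. Let $\mathcal B$ denote the right side of the inequality to be proved. We have shown that the time integral of the first integral in \eqref{dI} is $O(\mathcal B)$, uniformly in $z$.

Finally,
\[
e\tilde n+n\tilde e-2p\tilde p=\tilde nd^2+n\tilde d^2+n\tilde n(v-\tilde v)^2\ge\tilde nd^2 .
\]
Taking $z=0$ gives $\iint|n'|^2\,da\,dt\lesssim\mathcal B$. For general $z$ we have $|\iint n'\tilde n'|\le\iint|n'|^2$, and hence $\iint\tilde nd^2\,da\,dt\lesssim\mathcal B$.
\end{proof}

\subsection{The interpolation estimate}

\begin{proof}[Proof of Lemma~\ref{interp}]
Let $f=|w|$ and $q=q(w)$, and regard $n_j$ as a function of $x_j$. By \eqref{kato},
\begin{equation}\label{nprime}
\int_{\R^2}n_j|\partial_jf|^2\,dx\le q,\qquad\int|n_j'|^2\,da\le4q .
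\end{equation}
Since $\sup n_j^{3/2}\le\frac32\|n_j\|_1^{1/2}\|n_j'\|_2$, we get $\int n_j^4\lesssim\|n_j\|_1^2\,q$. This is the second inequality.

For the other two, let $\theta(s)=\min\{1,(2s-1)_+\}$ and put
\[
f_1=f\,\theta(n_2/n_1),\qquad f_2=f\,\theta(n_1/n_2).
\]
Here $f_j=0$ where $n_j=0$; at such points $f=0$ too. Then $f_1=f$ where $n_1\le n_2$, and $f_2=f$ where $n_2\le n_1$. The factor $\theta(n_2/n_1)$ vanishes unless $n_1\le2n_2$, and its derivative vanishes unless $n_2\le n_1\le2n_2$. Therefore
\[
n_1|\partial_2f_1|^2\lesssim n_2|\partial_2f|^2+f^2|n_2'|^2/n_2 ,
\]
with the last term read as $0$ where $n_2=0$. By \eqref{nprime}, the right side has integral $\lesssim q$ over $\R^2$. On the line $\ell^1_a$ we have $\sup f_1^4\le4n_1\int|\partial_2f_1|^2dx_2$. Integrating in $a$, and arguing in the same way for $f_2$, we obtain
\begin{equation}\label{sup}
\int\sup_{\ell^1_a}f_1^4\,da+\int\sup_{\ell^2_a}f_2^4\,da\lesssim q .
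\end{equation}

For either $j$, pointwise, $f^6/n_j\le f^2f_1^4/n_1+f^2f_2^4/n_2$. The integral of the right side is at most the left side of \eqref{sup}. This proves the first inequality.

For the third, note that $f^2\le f_1^2+f_2^2$, and that the marginals of $k_h$ have $L^2(\R)$ norm $\lesssim h^{-1/2}$. Cauchy--Schwarz and \eqref{sup} give $k_h*f_j^2\lesssim h^{-1/2}q^{1/2}$.
\end{proof}

\subsection{The estimates for the Dirac operator}

\begin{proof}[Proof of Lemma~\ref{spectral}]
Fix a time. Let $\chi_0$ be the spectral projection of $\Dir$ to $|\lambda|\le1$, and let $\chi_l$, $l\ge1$, be the projection to $2^{l-1}<|\lambda|\le2^l$. Put
\[
\|w\|_*=\sum_{l\ge0}2^{l/2}\|\chi_lw\|_2 .
\]
Since $|m|\ge2/5$ on $\frac12\le|\lambda|\le1$, hypothesis \eqref{B} with $h=2^{-l}$ gives $\|\chi_l\psi\|_2\lesssim\eps2^{-\sigma l}$. It follows that $\|\chi_l\phi_h\|_2\lesssim\eps2^{-\sigma l}\min\{h2^l,(h2^l)^{-1}\}$. Summing,
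\begin{equation}\label{star}
\|\psi\|_*\lesssim\eps,\qquad\|\phi_h\|_*\lesssim\eps h^{\sigma-1/2}.
\end{equation}

Let $b=\|\psi\|_4^2$. By \eqref{weitz} and the inequality $\|w\|_4^2\lesssim\|w\|_2\|Dw\|_2$,
\[
\|Dw\|_2^2\le\|\Dir w\|_2^2+Cb\|w\|_2\|Dw\|_2 .
\]
Thus $\|Dw\|_2\lesssim\|\Dir w\|_2+b\|w\|_2$. Applying this to each $\chi_l\psi$ gives $\|\psi\|_4\lesssim(1+b)^{1/2}\|\psi\|_*$, that is, $b\lesssim\eps^2(1+b)$. Hence $b\lesssim\eps^2$, which proves the first two assertions.

Let $w$ be $\psi$ or $\phi_h$, and put $w_l=\chi_lw$. Then $\|Dw_l\|_2\lesssim2^l\|w_l\|_2$, and the trace inequality gives $\|w_l\|_{L^2(\ell^j_a)}\lesssim2^{l/2}\|w_l\|_2$. In particular $n_j\lesssim\|w\|_*^2$. If $H$ is a half-plane bounded by some $\ell^j_a$, then
\[
\Big|\int_H\langle D_jw_l,iw_{l'}\rangle\,dx\Big|\lesssim2^{(l+l')/2}\|w_l\|_2\|w_{l'}\|_2 .
\]
For $l\le l'$ this is immediate. For $l>l'$ we integrate by parts and use the trace bound on the boundary term. Summing in $l,l'$ and using \eqref{star} gives the bounds on $P$.
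\end{proof}

\begin{proof}[Proof of Lemma~\ref{resolvent}]
For (a) we conjugate by an exponential weight, as in \cite{CT}. Let $\eta=\Res_\pm\xi$, fix $x$, and put $\omega(y)=e^{-|y-x|/2h}$. Then
\[
(1\pm ih\Dir)(\omega\eta)=\omega\xi\pm ih(\partial_k\omega)\gamma_k\eta ,
\]
and $h|\nabla\omega|=\omega/2$. Since $\Dir$ is self-adjoint,
\[
\big(\|\omega\eta\|_2^2+h^2\|\Dir(\omega\eta)\|_2^2\big)^{1/2}\le\|\omega\xi\|_2+\tfrac12\|\omega\eta\|_2 .
\]
Lemma~\ref{spectral} and $h\le1$ now give $\|\omega\eta\|_2+h\|\omega D\eta\|_2\lesssim\|\omega\xi\|_2$, which is (a).

For (b), divide $\ell^j_a$ into segments $I$ of length $h$, and let $\Sigma$ be a square having $I$ as a side. By the trace theorem and (a), for every $x\in I$,
\[
h^{-1/6}\|\eta\|_{L^6(I)}\lesssim h^{-1}\|\eta\|_{L^2(\Sigma)}+\|D\eta\|_{L^2(\Sigma)}\lesssim[\xi]_h(x)\le[w]_h(x).
\]
Summing sixth powers and using Minkowski's inequality, we obtain
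\[
\|\eta\|_{L^6(\ell^j_a)}^2\lesssim\|k_h*|w|^2\|_{L^3(\ell^j_a)}\le\int k_h(y)\|w\|_{L^6(\ell^j_{a+y_j})}^2\,dy .
\]
Jensen's inequality with the exponent $3/2$ gives (b).

For (c), let $\eta=(1+h^2\Dir^2)^{-1}\xi$, which is regular and hence bounded. By \eqref{weitz} and Kato's inequality for the Laplacian,
\[
(1-h^2\Delta)|\eta|\le|\xi|+h^2|W||\eta|
\]
in the sense of distributions. The kernel of $(1-h^2\Delta)^{-1}$ is $K_h=h^{-2}K(\cdot/h)$, where the Bessel kernel $K$ is positive and satisfies $\int K^2e^{|x|}dx<\infty$. By Cauchy--Schwarz,
\[
|\eta|\le K_h*|\xi|+h^2\|K_h\|_2\|W\|_2\|\eta\|_\infty\lesssim[\xi]_h+h\eps^2\|\eta\|_\infty .
\]
The last term is absorbed.
\end{proof}

\subsection{The local theory}

\begin{proof}[Proof of Proposition~\ref{local}]
We first record the usual energy inequality. Let $u$ be a smooth solution on $\R^2$, or on a square torus of side $L\ge1$, with values in a compact set $\mathcal K\subset N$. Put $\mathcal E_\nu=\sum_{l\le\nu}\|D^l\psi\|_2^2$.

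By induction from \eqref{psi} and \eqref{divcurl}, $(D_0-iD_kD_k)D^l\psi$ is a sum of contractions of $\nabla^rR(u)$ with $r+3$ factors $D^{l_1}\psi,\dots,D^{l_{r+3}}\psi$, where $l_1+\dots+l_{r+3}=l-r$. The Gagliardo--Nirenberg inequalities hold for sections of a bundle with a metric connection \cite{DW}, with constants independent of the connection and of $L$. For $l\le\nu$ and $\nu\ge2$, they bound the $L^2$ norm of such a term by
\[
C\|\psi\|_\infty^{r+2}\mathcal E_{\nu-r}^{1/2}\le C'\|\psi\|_\infty^2\|\psi\|_2^r\,\mathcal E_\nu^{1/2}.
\]
Therefore
\begin{equation}\label{energy}
\frac{d}{dt}\mathcal E_\nu\le C(\nu,\mathcal K,\|\psi\|_2)\,\|\psi\|_\infty^2\,\mathcal E_\nu\qquad(\nu\ge2).
\end{equation}

We use the following theorem of Ding and Wang \cite{DW}. A smooth map from a closed manifold to a complete K\"ahler manifold generates a smooth Schr\"odinger flow for a short time. This time is bounded below in terms of the domain, a compact set containing the range of the map, and a Sobolev norm of its differential.

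As in that paper, we pass to the plane through large tori. The map $u_0$ tends to $o$ at infinity, so we may cut off $\exp_o^{-1}u_0$ outside a large disc and regard the result as a map on a torus of side $L$. Each $\mathcal E_\nu(0)$ stays bounded as $L\to\infty$, and $\|\psi\|_\infty^2+\|\psi_0\|_\infty^2\lesssim\mathcal E_3$. By \eqref{energy}, the periodic solutions exist on a common time interval, stay within distance $1$ of the range of their data, and have each $\mathcal E_\nu$ bounded there. A subsequence converges locally smoothly to a smooth solution on the plane. Its time of existence is bounded below in terms of $\mathcal E_3(0)$ and a compact set containing the range of $u_0$.

Uniqueness is proved in \cite{Mc,SW} for targets of bounded geometry, by comparing two solutions through parallel transport along short geodesics. On a compact time interval two smooth solutions take values in a common compact set. The argument involves only a neighbourhood of that set, so it applies here.

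Suppose finally that $T_*<\infty$ and that the quantity in the statement is finite. By \eqref{psi}, $D_0\Dir\psi=-i\Dir^2(\Dir\psi)+E\psi$, and $|E|\le2|\psi||\psi_0|$. Since $\psi_0=-i\Dir\psi$,
\[
\frac d{dt}\|\psi_0\|_2^2\le4\|\psi\|_\infty^2\|\psi_0\|_2^2 .
\]
Thus $\|\psi_0\|_2$ is bounded on $[0,T_*)$. The function $x\mapsto\dist(u(t,x),u_0(x))$ is then bounded in $L^2$ and its gradient is bounded in $L^4$, uniformly in $t$. By Morrey's inequality it is uniformly bounded. As $N$ is complete, $u$ takes values in a compact set on $[0,T_*)$. Now \eqref{energy} bounds every $\mathcal E_\nu$ up to $T_*$, and the solution extends beyond $T_*$. This is a contradiction.
\end{proof}

\end{document}
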